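\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\def\k{\Bbbk}
\def\eps{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bN}{\mathbf N}
\newcommand{\bS}{\mathbf S}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\nil}{nil}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
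\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Freezing an Isolated Singularity]{Freezing an Isolated Singularity by an Embedded Point or by Additional Branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Cohen--Macaulay isolated singularity of positive dimension is defined over the algebraic closure of the prime field if and only if it can be frozen by an embedded point. This means that it is the reduction of an isolated non-normal singularity all of whose deformations are trivial on the reduction. For curves the embedded point can be replaced by additional branches, so that the resulting curve is reduced. The result holds in every characteristic and for deformations over non-reduced bases. In particular, every reduced curve singularity over $\Qbar$ is a union of branches of a reduced curve singularity that has only $\delta$-constant deformations.
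\end{abstract}

\tableofcontents

\section*{Introduction}

The delta invariant is upper semicontinuous in flat families of reduced curves. Over a normal base it is constant exactly when the fibers can be normalized simultaneously (Teissier \cite{Te80}, Chiang-Hsieh and Lipman \cite{CL06}). Since flat limits of reduced curves may have embedded points, the theory was carried over to generically reduced curves in \cite{BG90} and to isolated non-normal singularities (INNS) of any dimension in \cite{Gr17}. Greuel and Pfister \cite{GP21} established it for families of INNSs over a principal ideal domain.

These theorems concern a given family. They lead to the question which families exist: how can a reduced singularity still deform after an embedded point has been put on it? Chen and Nollet \cite{CN12} showed that embedded points of multiplicity at most three on a local complete intersection of codimension two can be detached. There is a parallel question for reduced curves, with additional branches in place of the embedded point. Non-smoothable curves go back to Mumford \cite{Mu75} and Pinkham \cite{Pi74}. Stevens \cite{St25} asked which singularities survive in the general fiber over a component of a versal base, and conjectured that they have only smooth branches.

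Our main result, Theorem \ref{thm.main}, shows that the only constraint is arithmetic. Let $R$ be a Cohen--Macaulay isolated singularity of positive dimension, for instance a reduced curve, a normal surface or an isolated complete intersection singularity. \emph{Then $R$ is defined over the algebraic closure of the prime field if and only if $R$ is the reduction of an INNS every deformation of which contains the trivial deformation of $R$. If $R$ is a curve, the same is true with a reduced curve that has $R$ as a union of branches.} So one embedded point can prevent every deformation of $R$, including the variation of its moduli. Like Belyi's theorem, this characterizes definability over $\Qbar$ by a geometric property. Consequences for the delta invariant, for simultaneous normalization and for Hilbert schemes of curves are drawn in Section \ref{sec.4}, where we also see that Stevens' conjecture fails.

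The proof builds on work on Murphy's law. Vakil's theorem on moduli of surfaces \cite{Va06} is used as an input. Erman \cite{Er12} transferred it to graded deformations of fat points and of curve singularities. From Jelisiejew \cite{Je20} we take the idea that, in the absence of deformations of negative weight, every deformation has an associated graded deformation. These papers prescribe the singularities of a \emph{base space}, whereas we have to control the singularities of all \emph{fibers}. For this we use a high jet of $R$ as the parameter space of a family of graded algebras and build the total space of this family into the singularity. The deformations of negative weight are removed by a Segre product, which works equally for fat points and for reduced curves.

We point out the limits of the result. The singularities that we construct have large embedding dimension, and we do not claim that they are rigid: the embedded point and the new branches may vary. We do not treat singularities $R$ that are not Cohen--Macaulay.
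\medskip

{\bf Notation:} $\k$ is an algebraically closed field and $\k_0\subset\k$ the algebraic closure of the prime field. A \emph{singularity} is a complete Noetherian local $\k$-algebra $(R,\fm)$ with residue field $\k$. It is \emph{isolated} if it is regular outside $\fm$, and \emph{defined over $\k_0$} if $R\cong\k[[x]]/I$ with $I$ generated by elements of $\k_0[[x]]$.

$\Art$ is the category of local Artinian $\k$-algebras with residue field $\k$. A \emph{small extension} is a surjection $A\to A/(\eta)$ with $\eta\ne0$ and $\eta\fm_A=0$. A \emph{deformation} of $R$ over $A$ is a flat $A$-algebra $R_A$ with $R_A\otimes_A\k=R$. We use freely that a map of flat $A$-modules is injective (resp.\ surjective) if it is so modulo $\fm_A$. Unadorned tensor products are over $\k$.

For a graded algebra $G=\k[T]/I$ generated in degree one, $T^1(G)_\nu$ is the space of homomorphisms $I\to G$ of degree $\nu$ modulo those induced by derivations. The \emph{Segre product} of two graded algebras is $B\circ H=\bigoplus_jB_j\otimes H_j$.

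\section{Frozen Singularities and Flat Filtrations}\label{sec.1}

\begin{definition}
Let $R'\to R$ be a surjection of singularities. We say that $R$ is \emph{frozen} in $R'$ if for every $A\in\Art$ and every deformation $R'_A$ of $R'$ the surjection lifts to a map of $A$-algebras $R'_A\to R\otimes A$.
\end{definition}

\begin{remark}\label{rm.quot}
We recall the deformation theory of quotients. Let $R=R'/J$, let $R'_A$ be a deformation of $R'$, and let $A\to\bar A$ be a small extension. Suppose that a flat quotient of $R'_A\otimes_A\bar A$ with special fiber $R$ is given. The obstruction to lifting it to a flat quotient of $R'_A$ lies in $\Ext^1_{R'}(J,R)$, and two liftings differ by an element of $\Hom_{R'}(J,R)$. For graded algebras the same holds with the parts of degree $0$.
\end{remark}

The first lemma is a form of finite determinacy, proved by Newton's method (compare \cite{El73}). It matters that the bound does not depend on $A$.

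\begin{lemma}\label{lem.det}
For every isolated singularity $R$ there is an integer $K$ with the following property. A deformation $R_A$ is trivial whenever $R\to R/\fm^K$ lifts to a map of $A$-algebras $R_A\to (R/\fm^K)\otimes A$.
\end{lemma}

\begin{proof}
Write $R=Q/I$ with $Q=\k[[x]]$ and $I=(f_1,\dots,f_m)$, and denote the maximal ideal of $Q$ also by $\fm$. Let $N=\Hom(I,R)\subset R^m$ and let $N_0\subset N$ be generated by the vectors $\partial f/\partial x_l$. By the Jacobian criterion $N/N_0$ has finite length. By the Artin--Rees lemma there is a $b$ with $N\cap\fm^nR^m\subset\fm^{n-b}N_0$ for all $n\ge b$. Put $K=2b+1$.

Lift $Q\to R$ to $Q\otimes A\to R_A$ in such a way that the composite map to $(R/\fm^K)\otimes A$ is the canonical one. The kernel is generated by the entries of a vector $F=f+h$, where $h$ has entries in $(I+\fm^K)\otimes\fm_A$. After multiplying $F$ by an invertible matrix they lie in $\fm^K\otimes\fm_A$.

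Suppose that they lie in $\fm^K\otimes\fm_A^j$. By flatness the class of $h$ in $R^m\otimes\fm_A^j/\fm_A^{j+1}$ belongs to $N\otimes\fm_A^j/\fm_A^{j+1}$. Hence
$$h=\sum_l\xi_l\,\partial f/\partial x_l+uf+h',$$
with $\xi_l\in\fm^{b+1}\otimes\fm_A^j$, a matrix $u$ over $Q\otimes\fm_A^j$, and a vector $h'$ over $\fm^K\otimes\fm_A^{j+1}$. In
$$(1-u)F=f+\sum_l\xi_l\,\partial f/\partial x_l+h'-uh$$
substitute $x-\xi$ for $x$. By Taylor's formula the result is congruent to $f$ modulo $\fm^{K}\otimes\fm_A^{j+1}$. After finitely many steps $F=f$.
\end{proof}

The next lemma is a local version of the retraction used in \cite{Je20}.

\begin{lemma}\label{lem.filt}
Let $\fq$ be an $\fm$-primary ideal of a singularity $R'$, and put $\Lambda=R'/\fq$ and $\bG=\gr_\fq R'$. Assume that $\bG$ is flat over $\Lambda$ and that $G=\bG\otimes_\Lambda\k$ satisfies $T^1(G)_\nu=0$ for $\nu<0$.

Then every deformation $R'_A$ has an ideal $\fq_A$ lifting $\fq$ such that all $R'_A/\fq_A^e$ are flat over $A$. In particular $\Lambda_A=R'_A/\fq_A$ is a deformation of $\Lambda$, and $\gr_{\fq_A}R'_A$ is a flat graded $\Lambda_A$-algebra lifting $\bG$.
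\end{lemma}

\begin{proof}
A composition series of $\Lambda$ gives a filtration of $\bG$ whose quotients are isomorphic to $G$. By flatness $T^1(\bG/\Lambda,G)=T^1(G)$. Hence $T^1(\bG/\Lambda,\bG)_\nu=0$ for $\nu<0$.

Write $R'=Q/I$ with $Q=\k[[x,T]]$, where the variables $T$ map to generators of $\fq$. Orders and initial forms refer to the $(T)$-adic filtration, and powers of ideals with exponent $\le 0$ are the unit ideal. Choose $f_i\in I$ of order $e_i$ whose initial forms $\bar f_i$ generate the kernel of $\k[[x]][T]\to\bG$. Then $I\cap(T)^e=\sum_i(T)^{e-e_i}f_i$ for all $e$. We claim:
\begin{itemize}
\item[$(*)$] There is a presentation $R'_A=(Q\otimes A)/I_A$, lifting that of $R'$, such that each $f_i$ lifts to an element $F_i\in I_A$ of order $\ge e_i$.
\end{itemize}
Assume $(*)$ and put $\fq_A=(T)R'_A$. Then $I_A\cap(T)^e$ maps onto $I\cap(T)^e$, so $\fq_A^e\otimes_A\k=\fq^e$ injects into $R'$. Therefore $R'_A/\fq_A^e$, $\fq_A^e$ and $I_A\cap(T)^e$ are flat over $A$. This gives the lemma, where flatness over $\Lambda_A$ follows from the fiberwise criterion. It also shows that a relation $\sum a_if_i=0$ with $\ord a_i\ge e-e_i$ lifts to a relation among the $F_i$ with the same bounds.

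We prove $(*)$ by induction along a small extension $A\to\bar A=A/(\eta)$. Lift the presentation and the $F_i$ from $\bar A$ to $A$, keeping the bounds on the orders. Then $F_i$ maps to $\eta h_i$ for some $h_i\in R'$. If $h_i\in\fq^{e_i}$ for all $i$, we correct the $F_i$ and are done. Otherwise let $\nu<0$ be maximal with $h_i\in\fq^{e_i+\nu}$ for all $i$, and let $\bar h_i\in\bG_{e_i+\nu}$ be the classes.

A homogeneous relation of degree $e$ among the $\bar f_i$ is the initial part of a relation $\sum a_if_i=0$ as above. Lift this to a relation over $\bar A$, and lift its coefficients to $A$ with the same bounds. The resulting combination of the $F_i$ lies in $\eta(T)^e$, whence $\sum a_ih_i\in\fq^e$. As $\nu<0$, the assignment $\bar f_i\mapsto\bar h_i$ is therefore a homomorphism of degree $\nu$. It vanishes in degree $0$, so it is defined on the ideal of $\bG$ in $\Lambda[T]$, and it is induced by a $\Lambda$-derivation.

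Thus $\nu=-1$ and $\bar h_i=\sum_l\lambda_l\,\partial\bar f_i/\partial T_l$ with $\lambda_l\in\Lambda$. Lift $\lambda_l$ to $R'$ and subtract $\eta\lambda_l$ from the image of $T_l$ in $R'_A$. For the new presentation we have $h_i\in\fq^{e_i}$ for all $i$.
\end{proof}

\section{Segre Products without Deformations of Negative Weight}\label{sec.2}

In this section we fix an integer $d\ge1$ and an algebra $\Lambda\in\Art$ defined over $\k_0$. Boldface letters denote graded $\Lambda$-algebras, and the same letters in ordinary type their special fibers.

\begin{definition}
A flat $\Lambda$-scheme (resp.\ flat graded $\Lambda$-algebra) \emph{remembers} $\Lambda$ if the following holds. Whenever it lifts to a flat $A$-scheme (resp.\ flat graded $A$-algebra) along a surjection $A\to\Lambda$ in $\Art$, this surjection has a section in $\Art$.
\end{definition}

\begin{lemma}\label{lem.vakil}
There is a smooth projective connected $\Lambda$-scheme $Y$ that remembers $\Lambda$.
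\end{lemma}

\begin{proof}
Let $\mathcal M$ be the moduli stack of smooth projective surfaces with very ample canonical bundle and reduced automorphism group. By \cite[Theorem 1.1, M2]{Va06}, every point of a scheme $Z$ of finite type over $\mathbb Z$ is connected to a point of $\mathcal M$ by a chain of smooth morphisms. Taking fiber products we get smooth morphisms $Z\leftarrow U\to\mathcal M$ with the given point in the image of $U$.

Since $\Lambda$ is defined over a finite extension of the prime field, $\Spec\Lambda$ is a connected component of $Z\times\Spec\k$ for a suitable $Z$. We obtain smooth morphisms $\Spec\Lambda\leftarrow U\to\mathcal M_\k$ with $U\ne\emptyset$. The first one has a section, which defines $Y$. If $Y$ lifts to $A$, the section extends to $\Spec A\to U$ because the second morphism is smooth. The composite $\Spec A\to U\to\Spec\Lambda$ is a retraction.
\end{proof}

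We now construct the two factors of our Segre product.
\medskip

{\bf The first factor.} Embed $Y$ by a high power of an ample line bundle, so that its homogeneous coordinate ring $\bC$ is flat over $\Lambda$ and $C$ is a domain. Put
$$\bS=\bC[x_0,z_1,\dots,z_{3d}]/(x_0\bC_+),$$
with new variables of degree one. This algebra is flat, and $S$ is reduced of depth $\ge3$. Choose a basis of $\bS_1$ containing $x_0$ and the $z_i$, and let $P$ be the polynomial ring over $\k$ on this basis. Let $c\ge6$ bound the degrees of a set of generators of the ideal of $S$ in $P$ and of a set of generating relations among them.

The open sets $U_1=\{x_0\ne0\}$ and $U_2=(\Spec C\smallsetminus0)\times\mathbb A^{3d}$ together are dense in $\Spec S$. So we can choose $n_0=\dim S_c$ points in $U_1\cup U_2$ such that evaluation $S_c\to\k^{n_0}$ is bijective. At least one of them lies in $U_1$. We scale the points in $U_1$ so that $x_0=1$ and regard them as \emph{constant} $\Lambda$-points of $\Spec\bS$. The points in $U_2$ lift by smoothness to $\Lambda$-points, and these have $x_0=0$. Let
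$$\bB\subset\Lambda^{n_0}[s]$$
be the image of $\bS$ under $f\mapsto(\text{values of }f)\,s^{\deg f}$. Evaluation $S_j\to\k^{n_0}$ is injective for $j\le c$ and surjective for $j\ge c$. Hence $\bB_j=\bS_j$ for $j\le c$ and $\bB_j=\Lambda^{n_0}s^j$ for $j\ge c$. Thus $\bB$ is flat, and $B=P/I$ is a subring of $\k^{n_0}[s]$ with a non-zero divisor of degree one. Let $D\ge c$ bound the degrees of generators of $I$.
\medskip

{\bf The second factor.} Choose $r\ge3d$ with $4(r-2)>D$, and distinct $\alpha_1,\dots,\alpha_5\in\k$. Let $H$ be one of the two complete intersections
$$H^{0}=\k[y_1,\dots,y_r]/(y_1^5,\dots,y_r^5),$$
$$H^{1}=\k[y_0,\dots,y_r]\Big/\Big(\prod_{l=1}^5(y_i-\alpha_ly_0),\ 1\le i\le r\Big),$$
and let $P'$ be the polynomial ring in the respective variables $y$. The algebra $H^0$ is Artinian and $H^1$ is the cone over $5^r$ reduced points.
\medskip

For a graded algebra $W$ generated in degree one, consider the Koszul complex $K^i(W)=\Hom(\bigwedge^iW_1,W)$ with differential $\partial$. Call $W$ \emph{$e$-deep} if for $i\le2$ every cocycle in $K^i(W)$ with values in $W_j$, $j\le e$, is a coboundary.

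\begin{lemma}\label{lem.deep}
\begin{enumerate}
\item $B$ is $5$-deep and $H$ is $D$-deep.
\item Let $W$ be $e$-deep and $j\le e$. Let $\lambda:\mathrm{Sym}^nW_1\to W_j$ be linear with $y\lambda(y'f)=y'\lambda(yf)$ for all $y,y'\in W_1$ and $f\in\mathrm{Sym}^{n-1}W_1$. Then $\lambda$ is multiplication by an element of $W_{j-n}$. In particular $\lambda=0$ if $j<n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In degrees $\le6$ the algebra $B$ agrees with $S$, which has depth $\ge3$. If $P'$ has $r'\ge r$ variables, the $i$-th cohomology of $K(H)$ is $\mathrm{Tor}^{P'}_{r'-i}(\k,H)$. This is concentrated in degree $5(r'-i)$, so it is represented by cocycles with values in $H_{4(r'-i)}$. For $i\le 2$ we have $4(r'-i)>D$.

(2) For fixed $f$ the map $y\mapsto\lambda(yf)$ is a $1$-cocycle. Hence $\lambda(yf)=y\lambda'(f)$ for a unique $\lambda'(f)\in W_{j-1}$. The map $\lambda'$ again satisfies the hypothesis, and we conclude by induction on $n$.
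\end{proof}

\begin{proposition}\label{prop.segre}
For both choices of $H$, the flat $\Lambda$-algebra $\bG=\bB\circ H$ remembers $\Lambda$, and $T^1(G)_\nu=0$ for $\nu<0$.
\end{proposition}

\begin{proof}
Let $x_a$ be the variables of $P$ and $T_{ab}=x_a\otimes y_b$. Then $G$ is a quotient of $\Sigma=P\circ P'=\k[T]/I_\Sigma$, where $I_\Sigma$ is generated by the $2\times2$ minors of $(T_{ab})$.
\smallskip

\emph{Step 1: every $\varphi:I_\Sigma\to G$ of degree $\nu\le0$ is induced by a derivation.} This is a variant of the rigidity of Segre cones (see \cite{Sch73}). The values
$$\Phi(a,a';b,b')=\varphi(T_{ab}T_{a'b'}-T_{ab'}T_{a'b})\in B_{2+\nu}\otimes H_{2+\nu}$$
define an element $\Phi\in K^2(B)\otimes K^2(H)$. Fix three rows and let $\psi(b',b'')$ be the corresponding components of $(\partial\otimes1)\Phi$. By Laplace expansion, $y_b\psi(b',b'')$ is the value of $\varphi$ on the $3\times3$ determinant with these rows and with columns $b,b',b''$. So it is alternating in $b,b',b''$, and
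$$y_b^2\,\psi(b',b'')=y_{b'}\,y_b\,\psi(b'',b)=0.$$
Since $H$ agrees with $P'$ in degrees $\le4$, we get $(\partial\otimes1)\Phi=0$. Exchanging rows and columns, and using that $z_1^2$ is injective on $B_{\le2}$, we get $(1\otimes\partial)\Phi=0$.

Thus $\Phi$ lies in the tensor product of the two spaces of cocycles. By Lemma \ref{lem.deep}(1), $\Phi=(\partial\otimes\partial)\xi$ with $\xi_{ab}\in G_{1+\nu}$. This says that $\varphi=\sum\xi_{ab}\,\partial/\partial T_{ab}$.
\smallskip

\emph{Step 2: $T^1(G)_\nu=0$ for $\nu<0$.} By Step 1 it suffices to show that a $\Sigma$-linear map $\varphi:J\to G$ of degree $\nu$ vanishes, where $J=\ker(\Sigma\to G)$. The ideal $J$ is generated by the spaces $g\otimes P'_n$ with $g\in I_n$, $n\le D$, and by the spaces $P_5\otimes g'$ with $g'$ an equation of $H$. In $\Sigma$ we have
\begin{equation}\label{eq.swap}
(x\otimes y)(g\otimes y'f)=(x\otimes y')(g\otimes yf)
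\end{equation}
for linear forms $x,y,y'$. Put $\lambda(f)=\varphi(g\otimes f)$. Then $y\lambda(y'f)-y'\lambda(yf)$ is killed by all $x$, so it is zero. Lemma \ref{lem.deep}(2) for $H$ gives $\lambda=0$. For $P_5\otimes g'$ we argue in the same way with the factors exchanged, using that $H$ has no socle in degrees $\le5$ and that $B$ is $5$-deep.
\smallskip

\emph{Step 3: $\bG$ remembers $\Lambda$.} Let $G_A$ be a flat graded lifting of $\bG$ along $A\to\Lambda$. Factor $A\to\Lambda\to\k$ into small extensions. By Step 1 with $\nu=0$, the map $\Sigma\to\bG$ lifts step by step to $G_A$. We obtain a graded map $\pi:\Sigma\otimes A\to G_A$. For each ring $A'$ in the chain define a homogeneous ideal $I_{A'}\subset P\otimes A'$ by
$$I_{A',n}=\{g\in P_n\otimes A'\mid \pi(g\otimes P'_n)=0\text{ in }G_A\otimes_AA'\}.$$
Let $n\le c$. Since $H_n\neq0$, we have $I_{\k,n}=I_n$, and $I_{\Lambda,n}$ is the kernel of $P_n\otimes\Lambda\to\bB_n=\bS_n$.

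We claim that $I_{A',n}\to I_{A'/(\eta),n}$ is surjective for each small extension in the chain. Lift an element of the target to $g\in P_n\otimes A'$. Then $\pi(g\otimes f)=\eta\lambda(f)$ with $\lambda:P'_n\to B_n\otimes H_n$. By \eqref{eq.swap} and Lemma \ref{lem.deep}(2) there is $g_1\in P_n$ such that $\lambda(f)$ is the class of $g_1\otimes f$ for all $f$. So $g-\eta g_1\in I_{A',n}$, as claimed.

Hence $L=(P_n\otimes A)/I_{A,n}$ reduces to $\bS_n$ over $\Lambda$ and to $B_n$ over $\k$. The natural map from $L$ to the free $A$-module $\Hom_\k(P'_n,G_{A,n})$ is injective modulo $\fm_A$. A minimal set of generators of $L$ is therefore linearly independent, and $L$ is free.

By the choice of $c$ it follows that the generators of the ideal of $S$ lift to $I_A$, and that all relations among them lift. So the elements of $I_A$ of degree $\le c$ define a flat lifting of $\bS$ to $A$. Dividing by the regular sequence $z_1,\dots,z_{3d}$ and taking $\Proj$ gives a flat lifting of $Y\sqcup\Spec\Lambda$. Since $Y$ remembers $\Lambda$, the map $A\to\Lambda$ has a section.
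\end{proof}

The algebra $\bB\circ H^0$ is Artinian. We attach to it a linear space of dimension $d$, which will later be replaced by the given singularity. Choose a basis $x'_1,x'_2,\dots$ of $P_1$ with $x_0=x'_1+\dots+x'_{3d}$, and now let $T_{ab}=x'_a\otimes y_b$. Let $I_E$ be the kernel of the map
$$\k[T]\to\k[e_1,\dots,e_d],\qquad T_{ii},\,T_{i+d,i+d},\,T_{i+2d,i+2d}\mapsto e_i\quad(1\le i\le d),$$
which sends all other variables to $0$. Note that $x_0\otimes y_i\mapsto e_i$. Let $\bG^+$ be the image of $\Lambda[T]$ in $(\bB\circ H^0)\times\Lambda[e]$.

\begin{proposition}\label{prop.plus}
$\bG^+$ is flat over $\Lambda$ and remembers $\Lambda$, and $T^1(G^+)_\nu=0$ for $\nu<0$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq.E}
I_\Sigma+I_E^2=(T)^2.
\end{equation}
Let $T_{ab}\in I_E$ and $1\le i\le d$. There is an index $l\ne a,b$ with $T_{ll}\mapsto e_i$, and the minor $T_{ll}T_{ab}-T_{lb}T_{al}$ is congruent to $T_{ll}T_{ab}$ modulo $I_E^2$. Modulo $I_E^2$ this product is the same for all three variables that map to $e_i$. Next, $T_{aa}T_{bb}$ is congruent to a minor for $a\ne b$. Finally, $(T_{aa}-T_{bb})(T_{aa}-T_{ll})\in I_E^2$ if $T_{aa},T_{bb},T_{ll}$ are the three variables that map to $e_i$. This accounts for $T_{aa}^2$ and proves \eqref{eq.E}.

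Write $\bG=\bB\circ H^0$, $G=\k[T]/I_G$ and $\fe=(e_1,\dots,e_d)\subset\k[e]$. By \eqref{eq.E} there is an exact sequence
$$0\to\Lambda\otimes\fe^2\to\bG^+\to\bG\to0.$$
So $\bG^+$ is flat, and its special fiber is $\k[T]/I^+$ with $I^+=I_G\cap I_E$ and $I_G/I^+=\fe^2$. We claim that
\begin{equation}\label{eq.ext}
\Ext^1_{\k[T]}(\fe^2,G)_\nu=0\quad\text{for }\nu\le0.
\end{equation}
The module $\fe^2$ has a linear resolution, so this group depends only on $G_{\le4}$, and we may replace $G$ by $S\circ P'$. The sequence $z_1\otimes y_1,\,z_2\otimes y_2$ is regular on $S\otimes P'$, hence on its direct summand $S\circ P'$. So $S\circ P'$ has depth $\ge2$. By \eqref{eq.E} its support meets that of $\fe^2$ only at the origin. This proves \eqref{eq.ext}.

Let $\varphi:I^+\to G^+$ have negative degree. By \eqref{eq.ext} the composite $I^+\to G$ extends to $I_G$, so it is induced by a derivation by Proposition \ref{prop.segre}. After subtracting this derivation, $\varphi$ takes values in $\fe^2$ and hence vanishes on quadrics. By \eqref{eq.E} the quadrics in $I^+$ generate $I^+$ locally at the prime $I_E$. As $\fe^2$ is torsion free over $\k[e]$, we get $\varphi=0$.

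Finally, $\Ext^1_{G^+}(\fe^2,G)_0$ injects into the group in \eqref{eq.ext}. By Remark \ref{rm.quot} every flat graded lifting of $\bG^+$ has a flat graded lifting of $\bG$ as a quotient. So $\bG^+$ remembers $\Lambda$.
\end{proof}

\begin{remark}\label{rm.const}
Let $B^c$ be the quotient of $B$ defining the constant points. The kernel of $\bB\to\Lambda\otimes B^c$ is killed by $x_0$. This gives the following property in the two cases that we need.
\begin{itemize}
\item[(C)] $\bG$ has a graded quotient $\Lambda\otimes G^c$, with $G^c$ a quotient of $\k[T]$, such that the kernel $\bN$ of $\bG\to\Lambda\otimes G^c$ is killed by linear forms $\vartheta_1,\dots,\vartheta_d\in\k[T]$.
\end{itemize}
For $\bG=\bG^+$ we take $\vartheta_i=x_0\otimes y_i$, and $G^c$ is the image of $\k[T]$ in $(B^c\circ H^0)\times\k[e]$. For $d=1$ and $\bG=\bB\circ H^1$ we take $\vartheta_1=x_0\otimes y_0$ and $G^c=B^c\circ H^1$.
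\end{remark}

\section{Freezing and the Field of Definition}\label{sec.3}

We now realize the algebras of Section \ref{sec.2} as associated graded rings. To do so we identify a system of parameters of $R$ with the linear forms $\vartheta_i$.

\begin{lemma}\label{lem.twist}
Let $R$ be a Cohen--Macaulay singularity, $\tau_1,\dots,\tau_d$ a system of parameters and $\Lambda=R/(\tau)$. Let $\bG$ be a graded quotient of $\Lambda[T]$ satisfying {\rm(C)}. Put
$$\widetilde\bG=\bG\times_{\Lambda\otimes G^c}(R\otimes G^c),$$
let $R_1$ be the $(T)$-adic completion of $\widetilde\bG/(\tau_1-\vartheta_1,\dots,\tau_d-\vartheta_d)$, and let $\fq=(T)R_1$. Then $\gr_\fq R_1=\bG$.
\end{lemma}

\begin{proof}
The ring $\widetilde\bG$ is a graded quotient of $R[T]$ with $\widetilde\bG/(\tau)=\bG$. Since $\tau_i\in\fq$, the ring $\gr_\fq R_1$ is a quotient of $\bG$. We compare lengths by means of the exact sequence
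$$0\to\bN/\bN_{\ge j}\to\widetilde\bG/\widetilde\bG_{\ge j}\to R\otimes(G^c/G^c_{\ge j})\to0.$$
The elements $\tau_i-\vartheta_i$ kill the left term. On the graded pieces of the filtration of the right term by degree they act like the $\tau_i$. So they form a regular sequence on the right term, of colength $\dim\Lambda\cdot\dim G^c_{<j}$. Hence the sequence stays exact modulo these elements, and
$$\dim_\k R_1/\fq^j=\dim_\k\bN_{<j}+\dim_\k\Lambda\cdot\dim_\k G^c_{<j}=\dim_\k\bG_{<j}.\qedhere$$
\end{proof}

We shall also use two classical results.
\begin{itemize}
\item[(A1)] An isolated singularity is the completed local ring of a $\k$-scheme of finite type \cite[Theorem 3.8]{Ar69}.
\item[(A2)] Let $(O,\fm)$ be the henselization of a local ring of a $\k$-scheme of finite type, or a complex analytic local ring. For every finite system of polynomial equations over $O$ there is an $n$ such that each solution modulo $\fm^n$ agrees modulo $\fm^2$ with a solution in $O$ \cite{Ar68,Ar69,PP75}.
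\end{itemize}

\begin{theorem}\label{thm.main}
Let $R$ be a Cohen--Macaulay isolated singularity of dimension $d\ge1$ over an algebraically closed field $\k$ of any characteristic. The following are equivalent.
\begin{enumerate}
\item[(a)] $R$ is defined over $\k_0$.
\item[(b)] $R$ is frozen in a singularity $R'$ such that $R'/\nil(R')=R$ and $\nil(R')$ has finite length.
\end{enumerate}
If $d=1$, they are also equivalent to:
\begin{enumerate}
\item[(c)] $R$ is frozen in a reduced curve singularity $R'$, of which it is a union of branches.
\end{enumerate}
In {\rm(b)} one can choose $R'$ and an integer $M$ such that for every deformation the kernel $\fn_A$ of $R'_A\to R\otimes A$ satisfies $\fn_A^M=0$.
\end{theorem}

\begin{proof}
Assume (a). Let $K$ be as in Lemma \ref{lem.det} and choose a system of parameters $\tau_1,\dots,\tau_d\in\fm^K$ defined over $\k_0$. We apply Section \ref{sec.2} to $\Lambda=R/(\tau)$.
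\smallskip

\emph{Construction of $R'$ in} (b). Let $\bG=\bG^+$ and let $R'=R_1$ be as in Lemma \ref{lem.twist}. The map $G^c\to\k[e]$ followed by $e_i\mapsto\tau_i$ defines a surjection $R'\to R$. On associated graded rings it induces $\bG^+\to\Lambda[e]=\gr_{(\tau)}R$. This is bijective in degrees $\ge M$ for some $M\ge 1$, because $H^0$ is Artinian. So the kernel $\fn$ of $R'\to R$ satisfies $\fn\cap\fq^M=0$ and has finite length. Since $R$ is reduced, $\fn=\nil(R')$.
\smallskip

\emph{Construction of $R'$ in} (c). Let $d=1$ and $\bG=\bB\circ H^1$. Let $\Gamma$ be the set of pairs of a point of $\Proj B$ and a point of $\Proj H^1$, the latter with $y_0=1$. Each $\gamma\in\Gamma$ gives a $\Lambda$-point $\ell_\gamma$ of $\Spec\bG$. Either $\ell_\gamma$ is constant and $\vartheta(\ell_\gamma)=1$, or $\vartheta(\ell_\gamma)=0$. Write accordingly $\Gamma=\Gamma_1\sqcup\Gamma_2$, where $\Gamma_1\ne\emptyset$. Evaluation embeds $\bG$ in $\Lambda^\Gamma[s]$, with equality in degrees $\ge M$. We may take $M$ invertible in $\k$.

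Put $O_1=R^{\Gamma_1}\times\Lambda[[s]]^{\Gamma_2}$, and let $s$ stand for $\tau$ in the factors $R$. Then $T\mapsto(s\ell_\gamma)_\gamma$ defines a map of $R$-algebras $R_1\to O_1$. It induces the inclusion $\bG\subset\Lambda^\Gamma[s]=\gr_{(s)}O_1$. In particular $R_1/\fq^M$ is a subring of $O_1/(s^M)$.

We replace the non-reduced factors $\Lambda[[s]]$ by the reduced curve $R^\sharp=R[s]/(s^M-\tau)$, which satisfies $R^\sharp/(s^M)=\Lambda[s]/(s^M)$. For
$$O=R^{\Gamma_1}\times(R^\sharp)^{\Gamma_2}$$
we thus have $O/(s^M)=O_1/(s^M)$. Let $R'\subset O$ be the preimage of $R_1/\fq^M$. This is a reduced curve singularity, and it maps onto each factor $R$; we fix one of them. The filtration $R'\cap s^jO$ has associated graded ring $\bG$. As $\bG$ is generated in degree one, it is the filtration by the powers of $R'\cap sO$. We denote this ideal again by $\fq$.
\smallskip

\emph{$R$ is frozen in $R'$.} In both cases $\gr_\fq R'=\bG$. Let $R'_A$ be a deformation. By Propositions \ref{prop.segre} and \ref{prop.plus} we can apply Lemma \ref{lem.filt}. It gives an ideal $\fq_A$ and a flat graded lifting of $\bG$ to $\Lambda_A=R'_A/\fq_A$. Since $\bG$ remembers $\Lambda$, the map $\Lambda_A\to\Lambda$ has a section. The section induces an isomorphism of deformations
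$$\Lambda\otimes A\cong\Lambda_A.$$
It remains to find a flat quotient $R_A$ of $R'_A$, with special fiber $R$, through which $R'_A\to\Lambda_A$ factors. Such an $R_A$ maps onto $(R/\fm^K)\otimes A$ and is trivial by Lemma \ref{lem.det}.

Let $d\ge2$. Then $\Ext^1_{R'}(\fn,R)=0$, since $\fn$ has finite length and $R$ has depth $\ge2$. By Remark \ref{rm.quot} there is a flat quotient $R_A=R'_A/\fn_A$. The ideal $\fn_A$ has finite length and so kills $\fq_A^j$ for large $j$. Since $\fq_A^j/\fq_A^{j+1}$ is a non-zero free $\Lambda_A$-module, we get $\fn_A\subset\fq_A$.

Let $d=1$, and in case (b) put $O=R$ and $s=\tau$. In both cases $\fq^j\cong s^jO$ for $j\ge M$, and a general linear form in the $T$ gives an element of $\fq$ that generates $sO$. Lift it to $t\in\fq_A$. Then $t:\fq_A^j\to\fq_A^{j+1}$ is bijective for $j\ge M$, because these modules are flat. Hence $O_A=\fq_A^M$, with the product $(a,b)\mapsto t^{-M}(ab)$, is a deformation of $O$. Multiplication by $t^M$ is a ring map $R'_A\to O_A$ that lifts $R'\to O$ and sends $\fq_A$ into $tO_A$. Let $R_A$ be the factor of $O_A$ that lifts the chosen factor $R$. Then $R'_A\to R_A$ is surjective. The induced surjection $\Lambda_A\to R_A/tR_A$ is bijective, since both sides are flat with special fiber $\Lambda$. So $R_A$ is as required.

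This proves that (a) implies (b) and (c). In case (b) the quotient $R_A$ is unique, because $\Hom(\fn,R)=0$. The map $\fq_A^M\to R_A$ is injective by flatness, and $\fn_A\subset\fq_A$. Hence $\fn_A^M=0$.
\smallskip

\emph{The converse.} Assume (b) or (c). Then $R'$ is an isolated singularity of dimension $d$. By (A1) we have $R'=\widehat{\mathcal O}_{X,x}$ and $R=\widehat{\mathcal O}_{Z,z}$ with $X,Z$ affine of finite type, where $X$ has dimension $d$ and is smooth outside $x$. Spread $X$ out to a flat affine family over the spectrum $V_0$ of a finitely generated $\k_0$-subalgebra of $\k$. After shrinking $V_0$, all fibers have dimension $d$ and finitely many non-smooth points. Let $\mathcal X\to V$ be the base change from $\k_0$ to $\k$. Then $X$ is the fiber over a $\k$-point $v\in V$.

Since $R$ is frozen, there is for every $n$ a surjection
$$\widehat{\mathcal O}_{\mathcal X,x}\to R\otimes\mathcal O_{V,v}/\fm_v^n$$
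over $\mathcal O_{V,v}$. Apply (A2) to the equations of $\mathcal X$. We obtain an \'etale neighbourhood $U$ of $(z,v)$ in $Z\times V$ and a $V$-morphism $U\to\mathcal X$, which is unramified after shrinking $U$. The points $v'\in V$ such that $(z,v')$ lies in the image of $U$ form a non-empty open set. It contains a $\k_0$-point $v'$ of $V_0$. Therefore $R$ is a quotient of the completed local ring of $\mathcal X_{v'}$ at a closed point $x'$, and $\mathcal X_{v'}$ is defined over $\k_0$.

If $x'$ is a smooth point, then $R$ is regular and (a) holds. Otherwise $x'$ is one of finitely many singular points, so it is defined over $\k_0$. Being reduced of pure dimension $d$, the ring $R$ is then a union of formal irreducible components of $\mathcal X_{v'}$ at $x'$. These components are defined over $\k_0$, because $\k_0$ is algebraically closed.
\end{proof}

\begin{example}
\begin{enumerate}
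\item The node $xy=0$ and the cusp $y^2=x^3$ can be frozen, in any characteristic, by an embedded point or by additional branches.
\item For $\lambda\in\mathbb C\smallsetminus\{0,1\}$ the four lines $xy(x-y)(x-\lambda y)=0$ can be frozen if and only if $\lambda$ is algebraic.
\item By \cite{CHWY26} every normal complex surface singularity has a non-trivial deformation. If it is defined over $\Qbar$, a suitable embedded point obstructs all of these.
\end{enumerate}
\end{example}

\section{The Delta Invariant and the Analytic Case}\label{sec.4}

Let $\k=\mathbb C$. We say that a complex germ is defined over $\Qbar$ if its completed local ring is. For an INNS with local ring $O$ of positive dimension, the invariants of \cite{Gr17,GP21} are
$$\eps=\dim_{\mathbb C}\nil(O),\qquad\delta=\dim_{\mathbb C}\overline O/O^{red}-\eps.$$
For a fiber $X_t$ they are summed over all non-normal points.

\begin{theorem}\label{thm.an}
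Let $(Z,0)$ be a Cohen--Macaulay isolated singularity of positive dimension that is defined over $\Qbar$.
\begin{enumerate}
\item There is an INNS $(X,0)$ with reduction $(Z,0)$ such that every deformation $\mathcal X\to S$ of $(X,0)$, over an arbitrary complex germ, has a representative with the following properties.
\begin{enumerate}
\item[(i)] $\mathcal X$ contains $Z\times S$ as a closed subspace over $S$, defined by a nilpotent ideal that is finite and flat over $S$.
\item[(ii)] Every fiber $X_t$ has reduction $Z$, and $\eps(X_t)$ and $\delta(X_t)$ are constant.
\item[(iii)] $\overline Z\times S\to\mathcal X$ is a simultaneous normalization.
\end{enumerate}
\item If $Z$ is a curve, it is a union of branches of a reduced curve germ $(X,0)$ such that every deformation $\mathcal X\to S$ of $(X,0)$ contains $Z\times S$ as a closed subspace over $S$.
\end{enumerate}
\end{theorem}

\begin{proof}
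Let $R=\widehat{\mathcal O}_{Z,0}$ and let $R'$ be given by Theorem \ref{thm.main}. By (A1), $R'$ is the completed local ring of a complex germ $(X,0)$, and $R$ corresponds to a union of irreducible components of $X^{red}$. This union is isomorphic to $(Z,0)$ by \cite{Ar68}.

Let $\mathcal X\subset\mathbb C^n\times S$ be a deformation. Let $u_0:Z\to\mathbb C^n$ be the inclusion and let $s_1,\dots,s_m$ generate $\fm_S$. We look for vectors $w_i$ over $\mathcal O_{Z\times S,0}$ such that $u_0+\sum s_iw_i$ satisfies the equations of $\mathcal X$. This system is solvable modulo every power of the maximal ideal, because $R$ is frozen. It therefore has a formal solution by \cite{PP75}, which also covers power series equations, and a convergent one by \cite{Ar68}. A solution defines a closed embedding $Z\times S\to\mathcal X$ over $S$. This proves (2).

In case (1) the ideal $\mathcal N$ of $Z\times S$ is flat over $S$ and its special fiber has finite length. So it is finite over $S$. By Theorem \ref{thm.main}, $\mathcal N^M$ vanishes modulo every power of $\fm_S$, whence $\mathcal N^M=0$. This is (i), and (ii) and (iii) follow from it.
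\end{proof}

\begin{corollary}
Let $C$ be a reduced complex projective curve whose singularities are defined over $\Qbar$. There is a generically reduced curve $X\subset\mathbb P^n$ with $X^{red}=C$ such that for all $X_t$ near $X$ in the Hilbert scheme, $X_t^{red}$ has the same singularities as $C$, up to analytic isomorphism.
\end{corollary}

\begin{proof}
In Theorem \ref{thm.main}(b) we have $\fn\cap\fq^M=0$. So $R'$ is the fiber product of $R$ and $R'/\fq^M$ over $R/\fq^MR$. We can therefore glue the finite scheme $\Spec R'/\fq^M$ to $C$ at each singular point. The result $X$ is a proper curve, hence projective. Now apply Theorem \ref{thm.an}(1) at each singular point.
\end{proof}

\begin{corollary}
Every reduced complex curve singularity $(Z,0)$ defined over $\Qbar$ is a union of branches of a reduced curve singularity all of whose deformations are $\delta$-constant. In particular, each of these deformations over a normal base admits a simultaneous normalization.
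\end{corollary}

\begin{proof}
Let $X$ be as in Theorem \ref{thm.an}(2). Choose a representative $\mathcal X\to S$ of its semiuniversal deformation that contains $Z\times S$ and is versal at every point, which is possible by openness of versality (see \cite{GLS07}). Choose $t\in S$ with $\delta(X_t)$ minimal. The delta invariant is upper semicontinuous near each singular point of $X_t$, so by minimality it is constant near each of them. The germ of $X_t$ at $(0,t)\in Z\times S$ contains $(Z,0)$ and has a $\delta$-constant versal deformation. The last assertion follows from \cite{Te80,CL06}.
\end{proof}

\begin{remark}
Let $Z$ be a singular branch defined over $\Qbar$ and let $X$ be as in Theorem \ref{thm.an}(2). The general fiber over \emph{every} component of the semiuniversal base of $X$ has a branch isomorphic to $Z$. So every branch defined over $\Qbar$ occurs in a generic curve singularity in the sense of \cite{St25}, whereas the conjecture made there allows only smooth branches.
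\end{remark}

\end{document}
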